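\documentclass{amsart}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LMA}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{CORO}[THM]{Corollary}
\newtheorem{EG}[THM]{Example}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,euscript}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\M}{\EuScript{M}}
\newcommand{\drop}{\smallsetminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[Hilbert functions of matroid algebras]{Lefschetz theorems for the
Hilbert functions of matroid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matroid represented in characteristic zero has an external, a central,
and an internal algebra, whose Hilbert functions are specializations of
the Tutte polynomial. We prove that for every matroid, representable or
not, the first two of these specializations are Hilbert functions of
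monomial algebras with the strong Lefschetz property. Thus the
inequalities of the $g$-theorem hold all the way to the peak, and every
nondecreasing initial segment of a matroid $h$-vector is a pure
$O$-sequence. We also prove a sharp Brunn--Minkowski inequality for
matroid $h$-vectors, and the inequalities of the $g$-theorem for broken
circuit complexes in characteristic zero.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\FF$ be a field of characteristic zero, and let $M$ be a $d$-by-$m$
matrix of rank $d$ whose columns $v_e\in V:=\FF^d$, for $e\in E$,
represent a matroid $\M$. Put $R:=\Sym(V^*)$, and for $0\neq p\in V^*$
let $\nu(p):=\#\{e:\ p(v_e)\neq0\}$. The \emph{external},
\emph{central}, and \emph{internal} algebras of $M$ are
$$A(M):=R/(p^{\nu(p)+1}),\qquad A^{0}(M):=R/(p^{\nu(p)}),\qquad
A^{-}(M):=R/(p^{\nu(p)-1}),$$
with $p$ ranging over all nonzero linear forms. The first is the algebra
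of Wagner \cite{W2} and of Postnikov, Shapiro, and Shapiro \cite{PSS}.
Their Poincar\'e polynomials are $t^{m-d}T_\M(x,t^{-1})$ with $x=1+t$,
$x=1$, and $x=0$ respectively, where $T_\M$ is the Tutte polynomial
\cite{AP,HR,W2}. These polynomials make sense for any matroid, and the
problem, going back to \cite{W1,W2}, is to find the inequalities which
govern their coefficients. The first example below shows what is at
stake, and the second shows the difficulty.

\begin{EG}\textup{
The central Hilbert function is the $h$-vector of the independence
complex of the dual matroid $\M^*$. The internal one is the $h$-vector of
the broken circuit complex of $\M^*$. For the graphic and cographic
matroids of a graph, these encode its reliability, flow, and chromatic
polynomials. An \emph{$O$-sequence} is the degree sequence of an order
ideal of monomials, and it is \emph{pure} if the ideal can be chosen with
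all its maximal elements in one degree. Stanley \cite{St} conjectured in
1977 that the central Hilbert function is always a pure $O$-sequence; see
\cite{Oh} for a recent account.}\end{EG}

\begin{EG}\textup{
A graded algebra has the \emph{strong Lefschetz property} if all powers
of some linear form act with maximal rank in all degrees. Theorem 1.12 of
\cite{W2} is half of this property for $A(M)$. The other half is false.
A triangle has external Hilbert function $(1,2,3,1)$, so its algebra
modulo any linear form is nonzero in degree two. For two disjoint
triangles the Hilbert function is $(1,4,10,14,13,6,1)$, and the algebra
modulo any linear form is nonzero in degree four. Hence no linear form
has maximal rank from degree three to degree four.}\end{EG}

Write $h_j$ for one of these Hilbert functions and $g_j:=h_j-h_{j-1}$.
Two kinds of inequalities are known. First, $(h_j)$ is logarithmically
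concave. This is due to Huh \cite{Huh} for the central and internal cases
in characteristic zero. For all matroids it is due to Ardila, Denham, and
Huh \cite{ADH} in the internal case, to Berget, Spink, and Tseng
\cite{BST} in the central case, and to Eur, Huh, and Larson \cite{EHL},
who answered Wagner's question, in the external case. Second, as in the
$g$-theorem for polytopes, $(g_j)$ is an $O$-sequence \emph{up to the
middle degree}. This is due to Hausel and Sturmfels \cite{HS} and Swartz
\cite{Sw} in the central case, and follows from \cite{W2} in the external
case in characteristic zero. But $(h_j)$ may go on increasing almost to
its last term.

Our main result is that the missing half of the Lefschetz theorem is true
numerically. For every matroid, in both the external and the central
case, $(g_j)$ is an $O$-sequence \emph{for as long as it is positive}
(Theorem 2.5). Equivalently, $(h_j)$ is the Hilbert function of a
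monomial algebra with the strong Lefschetz property (Corollary 2.6). The
central case is one of the hypotheses on which H\`a, Stokes, and Zanello
\cite{HSZ} base their approach to Stanley's conjecture. It shows that
every matroid $h$-vector is a pure $O$-sequence up to its peak
(Corollary 2.7). The same method shows that in the central case
$h_j^{1/(d-1)}$ is concave (Theorem 2.9). This strengthens logarithmic
concavity, and is an analogue in all ranks of the concavity found for
$d=2$ in Theorem 2.5 of \cite{W2}.

Section 1 contains the algebra behind these results. There we also embed
$A^-(M)$ in a product of algebras
$\FF[x_1,\ldots,x_s]/(x_1^2,\ldots,x_s^2)$, and deduce half of the strong
Lefschetz property for it (Theorem 1.7). Swartz \cite{Sw} showed that
this can fail for the face ring of a broken circuit complex, and left
open whether its numerical consequences hold; see also \cite{JL}.
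Corollary 2.10 shows that they do for all matroids representable in
characteristic zero, and so for all graphs.

\section{Algebraic Structure}

Let $\M$ be any matroid of rank $d$ on a set $E$ of size $m$, with rank
function $r$. For $J\subseteq E$ put
\begin{equation}\label{H}
H_J(t):=\sum_{S}t^{\#J-\#S}(1-t)^{\#S-r(S)}.
\end{equation}
The sum is over all $S\subseteq J$ in the \emph{external case}, and over
those with $r(S)=d$ in the \emph{central case}. Then $H(\M):=H_E$ is the
corresponding Poincar\'e polynomial. We treat the two cases together. The
coefficients of $t^j$ in $H_E$, $H_{E\drop e}$, and $H_{E\drop\{e,f\}}$
are denoted by $h_j$, $h_j^e$, and $h_j^{ef}$, and we put
$g_j^e:=h_j^e-h_{j-1}^e$.

Deleting a loop does not change $H(\M)$. If $e$ is not a loop then
\begin{equation}\label{dc}
H(\M)=H(\M/e)+tH_{E\drop e}.
\end{equation}
Here $H_{E\drop e}=H(\M\drop e)$, except that $H_{E\drop e}=0$ when $e$
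is a coloop in the central case. By induction, $h_0=1$ and $h_j>0$ for
all $0\leq j\leq\deg H(\M)$. For a loopless matroid this degree is $m$ in
the external case and at most $m-d$ in the central case. In the central
case, differentiating \eqref{H} gives
\begin{equation}\label{euler}
\sum_{e\in J}H_{J\drop e}=(1-t)H_J'+(\#J-d)H_J.
\end{equation}

As in \cite{ADH,BST,EHL}, we express the $h_j$ as intersection numbers on
a Bergman fan. We need a model in which the $h^e_j$ and $h_j^{ef}$ appear
as well.

Suppose that $\M$ is loopless. Let $X_\M$ be the set of $w\in\RR^E$ whose
maximum on each circuit is attained at least twice. Thus, on $X_\M$,
\begin{equation}\label{cl}
w_e\leq\max\{w_f:\ f\in I\}\quad\mbox{whenever $e$ is in the closure of $I$.}
\end{equation}
Let $X=X_\M\times\RR^N$, a space of dimension $n=d+N$. A \emph{piecewise
linear function} on $X$ is the restriction of a continuous function which
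is linear on the cones of some complete rational fan in
$\RR^E\times\RR^N$. It is \emph{convex} if it is the restriction of a
convex function of this kind. Piecewise linear functions generate a
graded ring of functions on $X$. We write $F\equiv G$ for congruence
modulo the ideal generated by the linear functions, and
$a_+:=\max(a,0)$.

Tropical intersection theory provides a linear functional $\deg$ on the
part of this ring of degree $n$, which vanishes when $F\equiv0$. We quote
the following properties.

\begin{PROP}\hfill\\
\textup{(a)}\ If $B$ is a basis of $\M$, then pullback along the
projection $X\to\RR^B\times\RR^N$ preserves $\deg$.\\
\textup{(b)}\ On a real vector space, $\deg F=0$ if $F$ is independent of
some coordinate. On $\RR^k\times\RR^l$, the degree of
$\max(0,\xi_1,\ldots,\xi_k)^i\max(0,\eta_1,\ldots,\eta_l)^{k+l-i}$ is $1$
if $i=k$, and $0$ otherwise.\\
\textup{(c)}\ If $\mu$ is piecewise linear on $X$, $F$ has degree $n$ on
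$X$, and $\tau$ is the last coordinate of $X\times\RR$, then
$\deg_{X\times\RR}((\mu-\tau)_+F)=\deg_XF$.\\
\textup{(d)}\ If $f_2,\ldots,f_n$ are convex and $f_1$ is either convex
or nonnegative, then $\deg(f_1\cdots f_n)\geq0$.\\
\textup{(e)}\ If $f_3,\ldots,f_n$ are convex, then the bilinear form
$(f_1,f_2)\mapsto\deg(f_1\cdots f_n)$ has at most one positive eigenvalue
on any finite-dimensional space of piecewise linear functions.
\end{PROP}

Parts (a) to (d) are standard instances of the projection formula and of
positivity \cite{AR,Fr}. Part (e) is the Hodge index theorem for
matroids. Up to sign, $X$ is the support of the Bergman fan of $\M$ with
$N+1$ coloops added. That fan is Lefschetz by \cite{AHK}, and hence so is
every quasi-projective simplicial fan with the same support
\cite[Theorem 1.6]{ADH}. Part (e) is the limiting form of the mixed
Hodge--Riemann relation in degree one \cite[Section 5]{ADH}, on a fan of
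this kind on whose cones all the given functions are linear.

Fix an integer $k\geq2$, and take $X:=X_\M\times\RR^k\times\RR^m$ with
coordinates $(w,\xi,\eta)$. Let $\alpha:=\max(0,\xi_1,\ldots,\xi_k)$, and
let
$$\delta:=\begin{cases}
\max(0,\eta_1,\ldots,\eta_m)&\mbox{in the central case,}\\
\max(0,\eta_1,\ldots,\eta_m,\ \max_{e}w_e)&\mbox{in the external case.}
\end{cases}$$
Put $\theta:=\delta-\alpha$, and for $e\in E$ put
$$y_e:=(\theta-w_e)_+,\qquad
\gamma_e:=\alpha+y_e=\max(\alpha,\delta-w_e),\qquad
\beta_e:=\delta-y_e.$$
The functions $\alpha$, $\delta$, and $\gamma_e$ are convex. Products
over a set $S$ are written $y_S$ and $\gamma_S$.

\begin{LMA}
Let $I$ be independent, and let $\#I+i+l=d+k+m$. Then
$\deg(y_I\alpha^i\delta^l)=1$ if $i=k$ and, in the central case, $I$ is a
basis. Otherwise this degree is zero.
\end{LMA}
\begin{proof}
Extend $I$ to a basis $B$. By \eqref{cl} the maximum of $w$ is attained
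on $B$, so by Proposition 1.1(a) we may compute on
$\RR^B\times\RR^k\times\RR^m$. Let $\delta'$ be obtained from $\delta$ by
omitting the $w_e$ with $e\in I$ from the maximum. Since $\alpha\geq0$,
we have $\delta=\delta'$ wherever either side of
$$y_I\alpha^i\delta^l=\alpha^i(\delta')^l\prod_{e\in I}(\delta'-\alpha-w_e)_+$$
is nonzero, so this identity holds everywhere. Proposition 1.1(c) removes
the coordinates in $I$ one at a time. What remains is the degree of
$\alpha^i(\delta')^l$ on $\RR^{B\drop I}\times\RR^k\times\RR^m$, which is
given by Proposition 1.1(b).
\end{proof}

\begin{THM}
If $J\subseteq E$ and $\#J+i+l=d+k+m$, then
$\deg(\gamma_J\alpha^i\delta^l)$ is the coefficient of $t^{k-i}$ in
$H_J(t)$.
\end{THM}
\begin{proof}
Let $e$ be in the closure of $I$. Where $y_I\neq0$ we have $w_e<\theta$
by \eqref{cl}, and so $y_Iy_e=y_I(\theta-w_e)\equiv y_I\theta$. Choosing
a maximal independent subset $I(S)$ of each $S\subseteq J$, we obtain
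$$\gamma_J=\sum_{S\subseteq J}\alpha^{\#J-\#S}y_S\equiv
\sum_{S\subseteq J}\alpha^{\#J-\#S}(\delta-\alpha)^{\#S-r(S)}y_{I(S)}.$$
Now apply Lemma 1.2 and compare with \eqref{H}.
\end{proof}

The relations used in this proof imitate the equivariant cohomology of
the closure of a linear space in a product of projective lines, the
variety of \cite{AB,HW}.

\begin{CORO}
The form $\la f,f'\ra:=\deg(ff'\gamma_E\delta^{d+k-2})$ has at most one
positive eigenvalue. For distinct $e,f\in E$ it satisfies
\begin{gather*}
\la\alpha,\alpha\ra=h_{k-2},\qquad\la\alpha,\delta\ra=h_{k-1},\qquad
\la\delta,\delta\ra=h_k,\\
\la\beta_e,\alpha\ra=h^e_{k-2},\qquad\la\beta_e,\delta\ra=h^e_{k-1},
\qquad\la\beta_e,\beta_f\ra=h^{ef}_{k-2},\\
\la\alpha-\beta_e,\delta-\beta_e\ra=0,\qquad
\la\alpha-\beta_e,\delta\ra\geq0.
\end{gather*}
\end{CORO}
\begin{proof}
The first claim is Proposition 1.1(e). Since
$y_e(\theta-y_e)=y_ew_e\equiv0$, we have
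$\gamma_e\beta_e\equiv\alpha\delta$ and
$(\alpha-\beta_e)(\delta-\beta_e)\equiv0$. The equalities follow from
these relations and Theorem 1.3. Finally
$\alpha-\beta_e\equiv(w_e-\theta)_+$, so the inequality follows from
Proposition 1.1(d).
\end{proof}

We turn to the internal algebra of a matrix $M$ over $\FF$. Regard
$\Sym(V)$ as the polynomial functions on $V^*$, with $R$ acting by
differentiation. The ideal defining $A^-(M)$ is the annihilator of the
space $W(M)$ of polynomials whose degree in each direction $p\neq0$ is at
most $\nu(p)-2$. By \cite{AP,HR},
\begin{equation}\label{dimW}
\dim W(M)=T_\M(0,1).
\end{equation}

An \emph{ear decomposition} is an ordered partition $(E_0,\ldots,E_s)$ of
$E$ in which each $E_i$ is a circuit of
$\M/(E_0\cup\cdots\cup E_{i-1})$, and $E_1,\ldots,E_s$ are independent in
$\M$. Each part raises the nullity by one, so $s=m-d-1$. Let $V_i$ be the
span of the columns in $E_0\cup\cdots\cup E_i$. For $i\geq1$ there is a
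nonzero combination $u_i$ of the columns in $E_i$ which lies in
$V_{i-1}$, and it is unique up to a scalar. Call $u_1,\ldots,u_s$ the
\emph{ear vectors}. Let $U(M)$ be the span of all products
$\prod_{i\in S}u_i$, over all ear decompositions and all
$S\subseteq\{1,\ldots,s\}$.

\begin{LMA}
We have $U(M)\subseteq W(M)$. If $e$ is neither a loop nor a coloop, then
$U(M)$ contains $U(M\drop e)$ and $v_eU(M\drop e)$, and its image modulo
$v_e$ contains $U(M/e)$.
\end{LMA}
\begin{proof}
Fix an ear decomposition and $p\neq0$, and let $E_i$ be the first part on
which $p$ does not vanish identically. Then $p$ vanishes on $V_{i-1}$,
hence on $u_1,\ldots,u_i$. Since $E_i$ is a circuit modulo $V_{i-1}$, the
form $p$ is nonzero on at least two of its columns. For $l>i$, if
$p(u_l)\neq0$ then $p$ is nonzero on some column in $E_l$. So $p$ is
nonzero on at most $\nu(p)-2$ ear vectors, which proves the first claim.

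Appending the part $\{e\}$, with ear vector $v_e$, to an ear
decomposition of $M\drop e$ proves the second claim.

For the third, take an ear decomposition $(E_0,\ldots,E_s)$ of $M/e$. Let
$i$ be least such that $E_0\cup\cdots\cup E_i$ spans $e$ in $\M$. In
$\M/(E_0\cup\cdots\cup E_{i-1})$ the element $e$ is a nonloop spanned by
$E_i$, and $E_i$ becomes a circuit when $e$ is contracted. Hence
$E_i\cup\{e\}$ is a circuit there. The span of the earlier parts maps
injectively to $V/\FF v_e$, and the contractions which define the later
parts are unchanged. So adding $e$ to $E_i$ gives an ear decomposition of
$M$, whose ear vectors reduce modulo $v_e$ to the given ones.
\end{proof}

Holtz and Ron \cite{HR} conjectured that $W(M)$ is spanned by products of
columns, but this is false \cite{AP}. Ear vectors are a substitute.

\begin{THM}
If $\M$ is connected and $m\geq2$, then $U(M)=W(M)$.
\end{THM}
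\begin{proof}
We use induction on $m$. For $m=2$ both spaces are $\FF$. For $m\geq3$,
by \eqref{dimW} and deletion and contraction, it suffices to find $e$
such that $U(M)\supseteq v_eW(M\drop e)$ and the image of $U(M)$ modulo
$v_e$ has dimension at least $T_{\M/e}(0,1)$.

The matroid $\M$ is an iterated $2$-sum, along a tree, of $3$-connected
matroids with at least three elements \cite[Section 8.3]{Ox}. A leaf of
this tree supplies either an element $e$ with both $\M\drop e$ and $\M/e$
connected, or a series pair $\{e,f\}$, or a parallel pair $\{e,f\}$.

In the first case, Lemma 1.5 and induction give both requirements. In the
second case $W(M\drop e)=0$ and $\M/e$ is connected, so the same argument
applies. In the third case $\M\drop e$ is connected, so $U(M)$ contains
both $v_eW(M\drop e)$ and $W(M\drop e)$. Degrees in a fixed direction add
under multiplication. Hence the elements of $W(M\drop e)$ divisible by
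$v_f$ form the space $v_fW(M\drop\{e,f\})$. The image of $W(M\drop e)$
modulo $v_e$ therefore has dimension
$$T_{\M\drop e}(0,1)-T_{\M\drop\{e,f\}}(0,1)=T_{(\M\drop e)/f}(0,1)
=T_{\M/e}(0,1),$$
as required.
\end{proof}

\begin{THM}
Suppose that $\M$ has $c$ components and no loops or coloops, and put
$s:=m-d-c$. Then $A^-(M)$ is a graded subalgebra of a product of copies
of $\FF[x_1,\ldots,x_s]/(x_1^2,\ldots,x_s^2)$. For general $p\in V^*$ and
$0\leq j\leq s/2$, the map $\cdot p^{s-2j}:A^-_j(M)\to A^-_{s-j}(M)$ is
injective.
\end{THM}
\begin{proof}
Suppose first that $c=1$. Each ear decomposition defines a homomorphism
from $R$ to $\FF[x_1,\ldots,x_s]/(x_1^2,\ldots,x_s^2)$ by
$p\mapsto\sum_ip(u_i)x_i$. The coefficient of $\prod_{i\in S}x_i$ in the
image of $f\in R$ is the pairing of $f$ with $\prod_{i\in S}u_i$. By
Theorem 1.6 the intersection of the kernels is the ideal defining
$A^-(M)$. This gives the embedding, and a general $p$ is nonzero on every
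ear vector.

For arbitrary $c$, the algebra $A^-(M)$ is a quotient of the tensor
product of the algebras of the components, and equals it by \eqref{dimW}.
So we may tensor the embeddings. In each factor of the target, a general
$p$ becomes a linear form with no zero coefficient. The $(s-2j)$-th power
of such a form is injective in degree $j$; see the proof of
\cite[Theorem 1.12]{W2}.
\end{proof}

\section{Numerics of the Hilbert functions}

Through Theorem 2.9, $\M$ is an arbitrary matroid, and we are in the
external or the central case.

\begin{LMA}
Consider a real symmetric form with at most one positive eigenvalue, and
a vector $\delta$ with $\la\delta,\delta\ra>0$. If $\la u,u\ra>0$,
$\la u,\delta\ra\geq0$, $\la v,v\ra\geq0$, and $\la v,\delta\ra>0$, then
$\la u,v\ra>0$.
\end{LMA}
\begin{proof}
Normalize so that $\la\delta,\delta\ra=1$. On $\delta^\perp$ the negative
of the form defines a seminorm. Write $u=\lambda\delta+u_0$ and
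$v=\mu\delta+v_0$ with $u_0,v_0\in\delta^\perp$. Then $\lambda>\|u_0\|$,
$\mu\geq\|v_0\|$, and $\mu>0$. Hence
$\la u,v\ra\geq\lambda\mu-\|u_0\|\,\|v_0\|>0$.
\end{proof}

\begin{LMA}
If $k\geq1$ and $g_k>0$, then $g_{k-1}>0$.
\end{LMA}
\begin{proof}
We have $g_0=1$. For $k\geq2$, delete the loops and apply Corollary 1.4
to the span of $\alpha$ and $\delta$. This gives
$h_{k-1}^2\geq h_{k-2}h_k$, the inequality of \cite{BST,EHL}. Since
$h_k>h_{k-1}>0$, it follows that $h_{k-1}>h_{k-2}$.
\end{proof}

The next result is the key step. It compares the first differences for
$\M$ and its deletions wherever the Hilbert function is increasing and
strictly convex.

\begin{PROP}
Let $\M$ be loopless, let $k\geq2$, and assume that $g_k>g_{k-1}>0$.\\
\textup{(a)}\ For every $e\in E$, $g^e_{k-1}\leq g_{k-1}$.\\
\textup{(b)}\ For some $e\in E$, $g^e_{k-1}>0$.
\end{PROP}
\begin{proof}
By Corollary 1.4, the numbers $\la\delta,\delta\ra=h_k$,
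$\la\theta,\delta\ra=g_k$, and $\la\theta,\theta\ra=g_k-g_{k-1}$ are all
positive.

For (a), put $\rho:=\alpha-\beta_e$, so that
$\delta-\beta_e=\rho+\theta$. Corollary 1.4 gives
$\la\rho,\delta\ra\geq0$ and
$$\la\rho,\rho\ra=-\la\rho,\theta\ra=g^e_{k-1}-g_{k-1}.$$
If this number were positive, Lemma 2.1 would give $\la\rho,\theta\ra>0$,
a contradiction.

For (b) in the central case, \eqref{euler} gives
$$\sum_{e\in E}g^e_{k-1}=kg_k+(m-d-k+2)g_{k-1}.$$
This is positive, because $h_k>0$ forces $k\leq m-d$.

For (b) in the external case, fix any $e$. On $X\times\RR$, with last
coordinate $\tau$, consider the convex functions
$$\hat\alpha:=\max(\alpha,\tau),\qquad
\hat\delta:=\max(\delta-w_e,\tau),\qquad\omega:=\max(0,\tau).$$
With $\mu:=\min(\alpha,\delta-w_e)$ we have
$$\hat\alpha\hat\delta\equiv(\alpha-\tau)_+(\delta-w_e-\tau)_+
=(\mu-\tau)_+(\gamma_e-\tau)\equiv(\mu-\tau)_+\gamma_e,$$
and $\omega\equiv(-\tau)_+$. Where $\tau<\mu$ we have
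$\hat\alpha=\alpha$ and $\hat\delta=\delta-w_e$. Moreover $\mu\geq0$,
since we are in the external case. Hence, for $i,l\geq0$,
$$\hat\alpha^{i+1}\hat\delta^{l+1}\equiv(\mu-\tau)_+\gamma_e\alpha^i\delta^l
\qquad\mbox{and}\qquad
\omega\hat\alpha^i\hat\delta^l\equiv(-\tau)_+\alpha^i\delta^l.$$
The form
$[f,f']:=\deg(ff'\hat\alpha\hat\delta\gamma_{E\drop e}\delta^{d+k-2})$ has
at most one positive eigenvalue, and $[\omega,\omega]\geq0$. By
Proposition 1.1(c) and Theorem 1.3,
\begin{gather*}
[\hat\alpha,\hat\alpha]=h_{k-2},\qquad[\hat\alpha,\hat\delta]=h_{k-1},
\qquad[\hat\delta,\hat\delta]=h_k,\\
[\omega,\hat\alpha]=h^e_{k-2},\qquad[\omega,\hat\delta]=h^e_{k-1}.
\end{gather*}
Here $h^e_{k-1}>0$, since $\M\drop e$ is loopless and $k-1\leq m-1$.
Lemma 2.1 now gives $g^e_{k-1}=[\hat\delta-\hat\alpha,\omega]>0$.
\end{proof}

For a set $C$ of monomials of degree $k$ in $z_1,z_2,\ldots$, let
$\partial C$ be the set of their divisors of degree $k-1$. Order the
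monomials of each degree so that the earlier of two has the smaller
exponent on the last variable at which they differ. Let $C_k(a)$ consist
of the first $a$ monomials of degree $k$, and put
$\partial_k(a):=\#\partial C_k(a)$. Macaulay's Theorem says that
$\partial C_k(a)$ is again an initial segment, and that
$\#\partial C\geq\partial_k(\#C)$ for every $C$. In the notation of
\cite{W2}, $\partial_k(a)\leq b$ means $a\leq\psi_{k-1}(b)$.

The members of $C_k(a)$ divisible by $z_1$ form the set
$z_1\partial C_k(a)$. In particular $\partial_k(a)\leq a$. The following
lemma is of a familiar kind; compare \cite{BFS}.

\begin{LMA}
For $k\geq2$ and positive integers $a$ and $b$,
$$\partial_k(a+b)\leq\max\{b,\ \partial_k(a)+\partial_{k-1}(b)\}.$$
\end{LMA}
\begin{proof}
Let $C$ consist of the first $a$ monomials of degree $k$ in
$z_2,z_3,\ldots$. Let $D:=C_{k-1}(b)$, and let $D_0$ be the set of its
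members not divisible by $z_1$, so that $\#D_0=b-\partial_{k-1}(b)$. The
set $C\cup z_1D$ has size $a+b$, and
$$\partial(C\cup z_1D)=(\partial C\cup D_0)\cup z_1\partial D.$$
Both $\partial C$ and $D_0$ are initial segments in the variables
$z_2,z_3,\ldots$, so one contains the other. The size of the displayed
set is therefore the stated maximum.
\end{proof}

\begin{THM}
Let $(h_j)$ be the external or the central Hilbert function of any
matroid, and let $\kappa$ be the largest index with $g_\kappa>0$. Then
$(g_0,g_1,\ldots,g_\kappa)$ is an $O$-sequence.
\end{THM}
\begin{proof}
By Lemma 2.2 all these terms are positive. It suffices to show that
\begin{equation}\label{mac}
\partial_k(g_k)\leq g_{k-1}\quad\mbox{whenever $k\geq1$ and $g_k>0$,}
\end{equation}
for then the sets $C_k(g_k)$ form an order ideal. We prove \eqref{mac} by
induction on $m$, and may assume that $\M$ is loopless. The inequality is
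clear if $k=1$ or if $g_k\leq g_{k-1}$. So let $k\geq2$ and
$g_k>g_{k-1}$.

By Proposition 2.3 there is an $e\in E$ such that $b:=g^e_{k-1}$
satisfies $0<b\leq g_{k-1}$. In particular $H_{E\drop e}=H(\M\drop e)$.
Put $b':=g^e_{k-2}$, and let $a$ and $a'$ be the first differences of the
Hilbert function of $\M/e$ in degrees $k$ and $k-1$. By \eqref{dc},
$$g_k=a+b\qquad\mbox{and}\qquad g_{k-1}=a'+b'.$$
Since $b\leq g_{k-1}<g_k$, we have $a>0$. By induction,
$\partial_k(a)\leq a'$ and $\partial_{k-1}(b)\leq b'$. Lemma 2.4 gives
$\partial_k(g_k)\leq\max\{b,a'+b'\}=g_{k-1}$.
\end{proof}

The passage from Theorem 2.5 to the next two corollaries is known
\cite{BMMNZ,HMNW}; we include the short construction.

\begin{CORO}
The external and central Hilbert functions of any matroid are Hilbert
functions of monomial algebras with the strong Lefschetz property.
\end{CORO}
\begin{proof}
Let $f_1,f_2,\ldots$ list an order ideal with degree sequence
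$(g_0,\ldots,g_\kappa)$, in order of nondecreasing degree. If $i\leq h_j$
then $\deg f_i\leq j$, and the converse holds when $j\leq\kappa$. With a
new variable $z_0$, let
$$\Gamma_j:=\{z_0^{\,j-\deg f_i}f_i:\ 1\leq i\leq h_j\}.$$
A divisor of degree $j-1$ of a member of $\Gamma_j$ has the form
$z_0^{\,j-1-\deg f_l}f_l$, with $l\leq h_j$ and $\deg f_l\leq j-1$. Then
$l\leq h_{j-1}$: for $j\leq\kappa$ this follows from the converse above,
and for $j>\kappa$ from $h_j\leq h_{j-1}$. So the $\Gamma_j$ form an order
ideal. In the corresponding algebra, $z_0^l$ sends the $i$-th member of
$\Gamma_j$ to the $i$-th member of $\Gamma_{j+l}$ whenever both exist.
Its rank is therefore $\min\{h_j,h_{j+l}\}$.
\end{proof}

\begin{CORO}
Let $(h_j)$ be the $h$-vector of the independence complex of a matroid.
If $h_0\leq h_1\leq\cdots\leq h_k$, then $(h_0,\ldots,h_k)$ is a pure
$O$-sequence. In particular, Stanley's conjecture holds for every matroid
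whose $h$-vector is nondecreasing up to its last nonzero term.
\end{CORO}
\begin{proof}
In the preceding proof, $z_0\Gamma_j\subseteq\Gamma_{j+1}$ for all $j<k$.
\end{proof}

This contains the case of truncations, due to Constantinescu, Kahle, and
Varbaro \cite{CKV}. It does not settle Stanley's conjecture in general,
since our order ideal has maximal elements in every degree after which
the $h$-vector drops.

\begin{EG}\textup{
The sequence $(1,4,8,13,18,23,29)$ is an increasing, logarithmically
concave $O$-sequence. Its differences $(1,3,4,5,5,5,6)$ form an
$O$-sequence up to degree five, well past the middle. So it satisfies all
the earlier inequalities quoted in the Introduction. Theorem 2.5 excludes
it, because $\partial_6(6)=6>5$.}\end{EG}

Using all the $\beta_e$ at once yields an inequality which depends on the
rank.

\begin{THM}
Let $(h_j)$ be the central Hilbert function of a matroid of rank
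$d\geq2$, that is, the $h$-vector of a matroid of corank $d$. If $j\geq1$
and $h_j>0$, then
\begin{equation}\label{bm}
(d-1)(h_j^2-h_{j-1}h_{j+1})\geq(h_{j+1}-h_j)(h_j-h_{j-1}),
\end{equation}
with equality for uniform matroids when $j<m-d$. Consequently,
$$2h_j^{1/(d-1)}\geq h_{j-1}^{1/(d-1)}+h_{j+1}^{1/(d-1)}.$$
\end{THM}
\begin{proof}
Assume that $\M$ is loopless, put $q:=m-d$, and apply Corollary 1.4 with
$k=j+1$. By \eqref{euler},
$$\sum_{e}h^e_i=(i+1)h_{i+1}+(q-i)h_i\qquad\mbox{and}\qquad
\sum_{f\neq e}h^{ef}_{j-1}=jh^e_j+(q-j)h^e_{j-1}.$$
The relation $\la\alpha-\beta_e,\delta-\beta_e\ra=0$ gives
$\la\beta_e,\beta_e\ra=h^e_{j-1}+h^e_j-h_j$. It follows that
$$\zeta:=(j+1)\delta+(q-j+1)\alpha-\sum_{e}\beta_e$$
satisfies $\la\zeta,\alpha\ra=\la\zeta,\delta\ra=\la\zeta,\beta_e\ra=h_j$
for all $e$. Hence $\la\zeta,\zeta\ra=(q+2-m)h_j=(2-d)h_j$. The Gram
matrix of $\alpha,\delta,\zeta$ is
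$$\left[\begin{array}{ccc}
h_{j-1}&h_j&h_j\\ h_j&h_{j+1}&h_j\\ h_j&h_j&(2-d)h_j
\end{array}\right].$$
It has exactly one positive eigenvalue, so its determinant is
nonnegative. With $a:=h_{j-1}/h_j$, $b:=h_{j+1}/h_j$, and $c:=d-1$, this
says that
$$\Phi(a,b):=(c-1)ab+a+b\leq c+1,$$
which is \eqref{bm}. For a uniform matroid and $j<m-d$ we have
$a=j/(j+c)$ and $b=(j+c+1)/(j+1)$, and equality holds.

Suppose that $a^{1/c}+b^{1/c}>2$. Scaling $(a,b)$ down gives a pair
$((1+\varepsilon)^c,(1-\varepsilon)^c)$ with $|\varepsilon|\leq1$, at
which $\Phi<c+1$. But by Bernoulli's inequality and the binomial theorem,
the value of $\Phi$ there is at least
$(c-1)(1-c\varepsilon^2)+2+c(c-1)\varepsilon^2=c+1$. This contradiction
completes the proof.
\end{proof}

The external analogue of this concavity holds for $d=2$ by \cite{W2}, but
fails for $d=3$. For the uniform matroid on seven elements the external
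Hilbert function ends with $21,7,1$, and $\sqrt{21}+1>2\sqrt7$.

\begin{CORO}
Let $(h_0,\ldots,h_s)$, with $h_s\neq0$, be the $h$-vector of the broken
circuit complex of a loopless matroid representable in characteristic
zero. Then $(g_0,g_1,\ldots,g_{\lceil s/2\rceil})$ is an $O$-sequence.
\end{CORO}
\begin{proof}
Coloops do not affect this $h$-vector, so delete them, and let $M$
represent the dual matroid. Then $(h_j)$ is the Hilbert function of
$A^-(M)$. Its top degree is the integer $s$ of Theorem 1.7, by the
embedding and the case $j=0$ of that theorem. A general $p$ is injective
on $A^-_j(M)$ for $j<s/2$. Hence $A^-(M)/(p)$ has dimension $g_j$ in each
degree $j\leq\lceil s/2\rceil$, and Macaulay's Theorem applies.
\end{proof}

We do not know whether Corollary 2.10 holds for all matroids, or whether
it extends to the peak as Theorem 2.5 does.

\begin{thebibliography}{99}

\bibitem{AHK} K. Adiprasito, J. Huh, and E. Katz, \emph{Hodge theory for
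combinatorial geometries}, Ann. of Math. \textbf{188} (2018).

\bibitem{AR} L. Allermann and J. Rau, \emph{First steps in tropical
intersection theory}, Math. Z. \textbf{264} (2010).

\bibitem{AB} F. Ardila and A. Boocher, \emph{The closure of a linear
space in a product of lines}, J. Algebraic Combin. \textbf{43} (2016).

\bibitem{ADH} F. Ardila, G. Denham, and J. Huh, \emph{Lagrangian geometry
of matroids}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem{AP} F. Ardila and A. Postnikov, \emph{Combinatorics and geometry
of power ideals}, Trans. Amer. Math. Soc. \textbf{362} (2010);
correction, \textbf{367} (2015).

\bibitem{BST} A. Berget, H. Spink, and D. Tseng, \emph{Log-concavity of
matroid $h$-vectors and mixed Eulerian numbers}, Duke Math. J.
\textbf{172} (2023).

\bibitem{BFS} A. Bj\"orner, P. Frankl, and R. Stanley, \emph{The number
of faces of balanced Cohen--Macaulay complexes and a generalized Macaulay
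theorem}, Combinatorica \textbf{7} (1987).

\bibitem{BMMNZ} M. Boij, J. Migliore, R. Mir\'o-Roig, U. Nagel, and
F. Zanello, \emph{On the shape of a pure $O$-sequence}, Mem. Amer. Math.
Soc. \textbf{218} (2012).

\bibitem{CKV} A. Constantinescu, T. Kahle, and M. Varbaro, \emph{Generic
and special constructions of pure $O$-sequences}, Bull. London Math. Soc.
\textbf{46} (2014).

\bibitem{EHL} C. Eur, J. Huh, and M. Larson, \emph{Stellahedral geometry
of matroids}, Forum Math. Pi \textbf{11} (2023).

\bibitem{Fr} G. Fran\c{c}ois, \emph{Cocycles on tropical varieties via
piecewise polynomials}, Proc. Amer. Math. Soc. \textbf{141} (2013).

\bibitem{HSZ} H.T. H\`a, E. Stokes, and F. Zanello, \emph{Pure
$O$-sequences and matroid $h$-vectors}, Ann. Comb. \textbf{17} (2013).

\bibitem{HMNW} T. Harima, J. Migliore, U. Nagel, and J. Watanabe,
\emph{The weak and strong Lefschetz properties for Artinian
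$K$-algebras}, J. Algebra \textbf{262} (2003).

\bibitem{HS} T. Hausel and B. Sturmfels, \emph{Toric hyperk\"ahler
varieties}, Doc. Math. \textbf{7} (2002).

\bibitem{HR} O. Holtz and A. Ron, \emph{Zonotopal algebra}, Adv. Math.
\textbf{227} (2011).

\bibitem{Huh} J. Huh, \emph{$h$-vectors of matroids and logarithmic
concavity}, Adv. Math. \textbf{270} (2015).

\bibitem{HW} J. Huh and B. Wang, \emph{Enumeration of points, lines,
planes, etc.}, Acta Math. \textbf{218} (2017).

\bibitem{JL} M. Juhnke-Kubitzke and D.V. Le, \emph{Flawlessness of
$h$-vectors of broken circuit complexes}, Int. Math. Res. Not. (2018).

\bibitem{Oh} S. Oh, \emph{Relaxed coparking functions and Stanley's
conjecture for matroid $h$-vectors}, arXiv:2609.17446.

\bibitem{Ox} J.G. Oxley, \emph{Matroid Theory}, 2nd ed., Oxford Univ.
Press, 2011.

\bibitem{PSS} A. Postnikov, B. Shapiro, and M. Shapiro, \emph{Algebras of
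curvature forms on homogeneous manifolds}, Amer. Math. Soc. Transl.
Ser. 2 \textbf{194} (1999).

\bibitem{St} R.P. Stanley, \emph{Cohen--Macaulay complexes}, in Higher
Combinatorics, Reidel, 1977.

\bibitem{Sw} E. Swartz, \emph{$g$-elements of matroid complexes},
J. Combin. Theory Ser. B \textbf{88} (2003).

\bibitem{W1} D.G. Wagner, \emph{The algebra of flows in graphs}, Adv. in
Appl. Math. \textbf{21} (1998).

\bibitem{W2} D.G. Wagner, \emph{Algebras related to matroids represented
in characteristic zero}, European J. Combin. \textbf{20} (1999). Theorem
numbers follow the cross-references in the arXiv version.

\end{thebibliography}
\end{document}
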